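\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cm}{\mathcal M}
\newcommand{\bm}{\overline{\mathcal M}}
\newcommand{\SP}{\operatorname{SP}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{Squeezing thickened surfaces in dimension $4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Sigma$ be a surface with boundary, of arbitrarily small area, and let $D$ be a disc of area $1$. We determine how large the genus of $\Sigma$ can be if $\Sigma\times D$ embeds symplectically into arbitrarily small enlargements of a ball or polydisk of integral size, or of a toric four-manifold with a lattice moment polygon. The answer is the number of interior lattice points of the polygon. For the punctured torus, the sharp constants are due to Hind and Kerman.
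\end{abstract}

\section{Introduction.}

This paper is about the room needed to embed the product of a surface and a disc. Write $D(\rho)$ for the open disc of area $\rho$, and set
$$B(c)=\{\pi(|z_1|^2+|z_2|^2)<c\}\subset\C^2,\qquad P(a,b)=D(a)\times D(b).$$
Let $\Sigma_G$ be the compact connected oriented surface of genus $G$ with one boundary circle. For a symplectic four-manifold $U$, define
$$
w_G(U)=\sup\{\rho:\ \Sigma_G\times D(\rho)\text{ embeds symplectically into }U\},
$$
where we are free to choose the area form on $\Sigma_G$. Its area may be as small as we like, so there is no volume obstruction. The numbers $w_G$ are non-increasing in $G$ and scale like areas. In particular $c(G)=1/w_G(B(1))$ is the infimal capacity of a ball containing $\Sigma_G\times D(1)$.

Guth \cite{guth} introduced embeddings of $\Sigma_1\times D(1)$ as a step in his construction of polydisk embeddings. Hind and Kerman \cite{hk} showed that this product fits into arbitrarily small enlargements of $B(3)$ and of $P(2,2)$. Their obstructions to stabilized embeddings, combined with Guth's main lemma, show that both constants are optimal. Thus $c(1)=3$. For $G\ge2$ we know of no lower bound in the literature other than $c(G)\ge c(1)$, and hence of nothing that prevents one ball from accommodating every genus. Our main result is the following.

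\begin{thm}\label{thm:ball}
Let $G\ge1$, and let $m\ge3$ be the least integer such that $G\le g_m:=\frac12(m-1)(m-2)$. Then
$$m-1<c(G)\le m.$$
Moreover, $c(G)=m$ if $G=g_m$ or $G=g_m-1$.
\end{thm}

So $\Sigma_G\times D(1)$ embeds into every ball of capacity greater than an integer $m$ exactly when a smooth plane curve of degree $m$ has genus at least $G$. We also obtain $c(2)=c(3)=4$, $c(5)=c(6)=5$, $c(9)=c(10)=6$, and so on. We do not determine the exact value of $c(G)$ for the remaining genera. The first of these is $G=4$, where the proof gives $9/2\le c(4)\le5$.

The lower bounds come from a more general inequality. Let $(X,\omega)$ be a closed rational symplectic four-manifold, that is, one diffeomorphic to $S^2\times S^2$ or to a blow-up of $\CP^2$. For $A\in H_2(X;\Z)$ put
$$
k(A)=\tfrac12\big(A^2+c_1(A)\big),\qquad g(A)=1+\tfrac12\big(A^2-c_1(A)\big).
$$
Call $A$ \emph{positive} if $A^2$, $\omega(A)$ and $c_1(A)$ are positive and $A\cdot E\ge0$ for every embedded symplectic sphere $E$ of square $-1$.

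\begin{thm}\label{thm:obs}
Suppose that $c_1\cdot[\omega]>0$, that $A$ is positive, and that $G>g(A)$. Then
$$
w_G(X)\le\frac{\omega(A)}{k(A)+\min(k(A),G)}.
$$
\end{thm}

This inequality is sharp on all polarized toric surfaces of positive sectional genus. Let $\Omega$ be a Delzant polygon with vertices in $\Z^2$, and let $X_\Omega$ be the associated toric manifold, normalized so that the sphere over an edge has area equal to the lattice length of that edge. Let $X_\Omega^\circ$ be the complement of these spheres.

\begin{thm}\label{thm:toric}
Suppose that $\Omega$ has $g\ge1$ interior lattice points, and put $V=2\operatorname{Area}(\Omega)$. For every open set $U$ with $X_\Omega^\circ\subset U\subset X_\Omega$,
$$
w_g(U)=1\qquad\text{and}\qquad w_{g+1}(U)\le\frac{V}{V+2}<1 .
$$
\end{thm}

For example, the critical genus of $P(p,q)$ is $(p-1)(q-1)$ for all integers $p,q\ge2$. In particular $w_G(P(2,G+1))=1$ for every $G\geq1$. Applying the theorem to the integral dilates of $\Omega$ also gives
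$$G\,w_G(U)^2\longrightarrow\operatorname{Area}(\Omega)=\operatorname{vol}(U)\qquad(G\to\infty),$$
although the embedded domains may have arbitrarily small volume.

\paragraph{Outline of the paper.}
Holomorphic curves through point constraints are a standard source of embedding obstructions \cite{gromov,hutchings}. A curve in the class $A$ can be made to pass through $k(A)$ points, and so to meet a slice $\Sigma_G\times\{w\}$ at least $k(A)$ times. We show that some curve meets it at least $k(A)+\min(k(A),G)$ times. This is the lower bound that the theorems of Riemann--Roch and Clifford give for the degree of a linear system of dimension $k(A)$ on a curve of genus $G$.

Our proof is topological. It combines the simplest of Macdonald's relations in the cohomology of a symmetric product \cite{macdonald} with a Lusternik--Schnirelmann argument, of the kind used for families of cycles in \cite{guthminimax}. We then degenerate the almost complex structure and show that each intersection point costs a whole disc $D(\rho)$.

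Section \ref{sec:frame} fixes the setting, and section \ref{sec:prelim} studies the cohomology of the moduli space of curves. Theorem \ref{thm:obs} is proved in section \ref{sec:obs} and applied in section \ref{sec:apply}. The embeddings come from the next statement, proved in section \ref{sec:constr}. It is an application of the inflation technique of Lalonde and McDuff (see \cite{mcduff}). For the closed manifold $X_\Omega$ it is also closely related to Biran's decomposition \cite{biran}.

\begin{thm}\label{thm:constr}
If $\Omega$ has $g$ interior lattice points, then $w_g(X_\Omega^\circ)\ge1$.
\end{thm}

\section{Geometric framework}\label{sec:frame}

Until the end of section \ref{sec:obs}, fix $X$, $A$ and $G$ as in Theorem \ref{thm:obs}, and write $k=k(A)\ge1$ and $\Sigma=\Sigma_G$. Fix a symplectic embedding of $\Sigma\times D(\rho)$ into $X$, and regard it as an inclusion. Let $\Sigma_0\subset\inte\Sigma$ be the complement of an open collar of $\partial\Sigma$.

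\paragraph{Almost complex structures.}
Choose a complex structure on $\Sigma$ compatible with its orientation. Identify $D(\rho)$ symplectically with $\C=\CP^1\setminus\{\infty\}$, equipped with the Fubini--Study form of total area $\rho$, and denote its coordinate by $w$. For an integer $n\ge2$, put
$$K_n=\Sigma\times\{|w|\le n\}\subset X .$$
We consider $\omega$-compatible almost complex structures on $X$ that agree with the product complex structure on $K_n$.

Since $\omega$ is exact on $K_n$, every non-constant closed holomorphic curve meets $X\setminus K_n$. Hence, for a generic such structure $J$, all simple closed $J$-holomorphic curves are Fredholm regular (see \cite{wendl}). We fix $n$ and such a $J$ throughout section \ref{sec:prelim}.

The simple connected curves of genus $\gamma$ in a class $B$ then form a manifold of dimension $2(c_1(B)-1+\gamma)$. By adjunction $\gamma\le g(B)$, with equality exactly for embedded curves. So this dimension is at most $2k(B)$, with equality exactly for embedded curves. If the manifold is non-empty, then $k(B)\ge0$ and
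$$B^2\ge c_1(B)+2\gamma-2\ge\gamma-1 .$$
Thus the only simple curves of negative square are embedded spheres of square $-1$, and these are isolated.

\paragraph{Curves in the class $A$.}
A \emph{cycle} is a finite sum $\sum m_iC_i$ of distinct simple connected $J$-holomorphic curves with positive integer multiplicities. We view cycles as currents, with the weak topology. A cycle is \emph{smooth} if it is a single embedded curve with multiplicity one. Let $\cm$ be the $2k$-dimensional manifold of smooth cycles in the class $A$. They all have genus $g(A)$. We use the following result.

\begin{theorem}[Taubes \cite{taubes}, Li--Liu \cite{liliu}]\label{thm:gr}
The Gromov invariant of $A$, which counts embedded holomorphic curves in the class $A$ through $k$ generic points for a generic almost complex structure, is $\pm1$.
\end{theorem}

Indeed, the condition $A\cdot E\ge0$ identifies this count with a Seiberg--Witten invariant. That invariant is $\pm1$ by wall crossing, because $b^+=1$, $b_1=0$, $k\ge0$ and $\omega(K_X-A)<0$; see also \cite{mcduff}. In general the count involves disconnected curves and multiply covered tori. Lemma \ref{le:strata} shows that these do not contribute here.

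\section{Preliminaries}\label{sec:prelim}

All cohomology in this section is \v Cech cohomology with coefficients in $\F$.

\subsection{The compactified moduli space.}

Fixing the classes, genera and multiplicities of the components divides the cycles in the class $A$ into countably many families. Each family is parametrized by an open subset of a product of moduli spaces of simple curves. The following dimension count is standard, and we include it for completeness.

\begin{lemma}\label{le:strata}
Every family other than $\cm$ has dimension at most $2k-2$.
\end{lemma}

\begin{proof}
Given a cycle in the class $A$, write $A=B+N$. Here $N$ is the contribution of the spheres of square $-1$, and $B=\sum m_iB_i$ is the contribution of the other components, so that $B_i^2\ge0$. The dimension of the family is even and at most $2\sum k(B_i)$.

We have $A\cdot N\ge0$ by assumption, and $B\cdot N\ge0$ by positivity of intersections. Therefore
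$$2k(A)-2k(B)=(A+B)\cdot N+c_1(N)\ge0,$$
with equality only if $N=0$. Furthermore,
$$k(B)=\sum_ik(m_iB_i)+\sum_{i<j}m_im_j\,B_i\cdot B_j,$$
$$2k(m_iB_i)-2k(B_i)=(m_i-1)\big(m_iB_i^2+2k(B_i)\big)\ge0 .$$
Hence $\sum k(B_i)\le k$.

Suppose that equality holds. Then $N=0$, the classes $B_i$ are pairwise orthogonal, and $m_i=1$ whenever $B_i^2>0$. Since $A^2>0$, some $B_i$ has positive square. Its orthogonal complement is negative definite because $b^+=1$, so there is no other component. The cycle is thus one simple curve of multiplicity one, and its family has dimension $2k$ only if the curve is embedded.
\end{proof}

Let $\bm$ be the closure of $\cm$ in the space of currents. By Gromov compactness, $\bm$ is a compact metrizable space of cycles, and every component of one of these cycles has geometric genus at most $g(A)$.

If a sequence in $\cm$ converges to a smooth cycle, that cycle already accounts for the whole genus $g(A)$. The Gromov limit then has no other components, and the convergence is smooth. So the topology induced on $\cm$ is its manifold topology. Being locally compact and dense, $\cm$ is open in $\bm$.

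\begin{lemma}\label{le:coh}
The natural map $H^q_c(\cm)\to H^q(\bm)$ is an isomorphism for $q=2k$ and is surjective for $q=2k-1$.
\end{lemma}

\begin{proof}
Put $Z=\bm\setminus\cm$. The parametrization of each family of cycles is continuous and locally injective. By Lemma \ref{le:strata}, $Z$ is therefore a countable union of compact sets, each homeomorphic to a subset of $\R^{2k-2}$. By the countable sum theorem \cite{engelking}, $Z$ has covering dimension at most $2k-2$. Thus $H^q(Z)=0$ for $q\ge2k-1$, and the claim follows from the exact sequence of the pair $(\bm,Z)$.
\end{proof}

In particular, evaluation on the mod $2$ fundamental class of $\cm$ defines a linear map $\int:H^{2k}(\bm)\to\F$.

\subsection{Slices.}

For $|w|\le1$, let $S_w=\inte\Sigma\times\{w\}$. This is a complex curve in $\inte K_n$, where every cycle is an analytic cycle.

No cycle in $\bm$ contains $S_w$. Otherwise the normalization of one of its components would contain a surface of genus $G>g(A)$. So the intersection $C\cdot S_w$ is a locally finite effective divisor on $\inte\Sigma$. By the invariance of local intersection numbers, it depends continuously on $(C,w)\in\bm\times\{|w|\le1\}$. By compactness, the number of its points in $\Sigma_0$, counted with multiplicity, is bounded by some integer $M\geq1$.

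Let $Y$ be a closed surface with a base point. Its symmetric products form a sequence
$$Y=\SP^1Y\subset\SP^2Y\subset\cdots,$$
where the inclusions add the base point. Let $f:\Sigma\to Y$ be a continuous map sending $\Sigma\setminus\inte\Sigma_0$ to the base point. Pushing divisors forward gives a continuous map
$$
\Phi_{f,w}:\bm\to\SP^MY,\qquad C\mapsto f_*(C\cdot S_w).
$$
Its homotopy class depends only on the based homotopy class of the induced map $\Sigma_0/\partial\Sigma_0\to Y$. In particular it is independent of $w$.

Take $Y=\CP^1$, so that $\SP^MY=\CP^M$, and take $f$ of degree one. We denote by
$$u\in H^2(\bm)$$
the pull-back of the hyperplane class under $\Phi_{f,w}$. It depends on neither $f$ nor $w$.

\begin{lemma}\label{le:power}
We have $\int u^k=1$.
\end{lemma}

\begin{proof}
Choose points $x_j=(z_j,w_j)\in\inte\Sigma_0\times\{|w|<1\}$, $1\le j\le k$, with the following properties.
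\begin{enumerate}
\item[a)] Every cycle in the class $A$ through all the $x_j$ is smooth.
\item[b)] The tuple $(x_1,\dots,x_k)$ is a regular value of the evaluation map to $X^k$ from the $4k$-dimensional manifold of curves in $\cm$ with $k$ marked points.
\item[c)] Every curve in $\cm$ through all the $x_j$ is transverse to $S_{w_j}$ at $x_j$, for each $j$.
\end{enumerate}
Almost every tuple has these properties. For a) this follows from Lemma \ref{le:strata}, and for b) from Sard's theorem. For c), note that a curve in $\cm$ contains no slice, so its tangencies with the slices are isolated. The marked curves with such a tangency at a marked point therefore form a null set, and its image in $X^k$ is null.

By a), b) and compactness, the cycles in the class $A$ through the $x_j$ form a finite set $\mathcal C\subset\cm$. By compactness and the implicit function theorem, their number is unchanged under small perturbations of $J$ and of the points. It is odd by Theorem \ref{thm:gr}.

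Let $f_j:\Sigma\to\CP^1$ map a small open disc about $z_j$ diffeomorphically onto $\C$, preserving orientation and sending $z_j$ to $0$, and let it send the rest of $\Sigma$ to the base point $\infty$. The divisors containing $0$ form a hyperplane $\Pi\subset\CP^M$. Hence $u^k$ is the pull-back of the class dual to $\Pi^k$ under
$$(\Phi_{f_1,w_1},\dots,\Phi_{f_k,w_k}):\bm\to(\CP^M)^k ,$$
and the preimage of $\Pi^k$ is $\mathcal C$.

By c), a curve $C$ near an element of $\mathcal C$ meets $S_{w_j}$ in a single point $(\zeta_j(C),w_j)$ near $x_j$. By b), the map $(\zeta_1,\dots,\zeta_k)$ is a local diffeomorphism. So each element of $\mathcal C$ has local intersection number $\pm1$ with $\Pi^k$, and $\int u^k=\#\mathcal C=1$ in $\F$.
\end{proof}

\subsection{Handles.}

A \emph{handle} is a compact subsurface $H\subset\inte\Sigma_0$ of genus one with one boundary circle.

\begin{lemma}\label{le:handle}
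For each handle $H$ there are classes $\alpha,\beta\in H^1(\bm)$ with the following properties.
\begin{enumerate}
\item The class $u+\alpha\beta$ vanishes on the closed set of cycles $C$ such that $C\cdot S_0$ has at most one point in $\inte H$, counted with multiplicity.
\item We have $\alpha y=0$ for every $y\in H^{2k-1}(\bm)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f:\Sigma\to T=\R^2/\Z^2$ map $\inte H$ diffeomorphically onto $T\setminus\{0\}$, preserving orientation, and send everything else to the base point $0$. Let $s:\SP^MT\to T$ be the sum map. Define $\alpha$ and $\beta$ by pulling back the two coordinate classes of $T$ under $s\circ\Phi_{f,0}$. Composing $f$ with a based map $T\to\CP^1$ of degree one shows that $u$ is also pulled back under $\Phi_{f,0}$, from a class on $\SP^MT$.

The closed set in (1) is $\Phi_{f,0}^{-1}(\SP^1T)$. On $\SP^1T=T$, the sum map is the identity and the class inducing $u$ is the generator of $H^2(T)$. This generator is the product of the two coordinate classes, which proves (1).

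For (2), we first show that $\alpha$ restricts to zero on the manifold $\cm$. Let $(C_t)_{t\in S^1}$ be a smooth loop in $\cm$. The curves $C_t$ are the fibres of a closed three-manifold $W\to S^1$, which comes with a smooth map $e:W\to X$.

Choose a regular value $w_0$, with $|w_0|<1$, of the function $w\circ e$ on $e^{-1}(\inte K_n)$. At a tangency between $C_t$ and $S_{w_0}$, the differential of $w\circ e$ would vanish along the fibre and so have rank at most one. Hence every $C_t$ is transverse to $S_{w_0}$, and the points of $C_t\cdot S_{w_0}$ move smoothly with $t$.

Let $\ell\subset\inte H$ be the preimage under $f$ of a generic nonzero level of the first coordinate of $T$. We may compute $\alpha$ using $\Phi_{f,w_0}$. Its value on the loop is then the number of times, mod $2$, that the moving points cross $\ell$. This is the mod $2$ intersection number of $e$ with the circle $\ell\times\{w_0\}$ in $X$. It is zero because $H_1(X;\F)=0$. Thus $\alpha|_\cm=0$.

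By Lemma \ref{le:coh}, any $y\in H^{2k-1}(\bm)$ is the image of some $y'\in H_c^{2k-1}(\cm)$. Then $\alpha y$ is the image of $\alpha|_\cm\cup y'=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:obs}}\label{sec:obs}

Put $h=\min(k,G)$. We must show that $(k+h)\rho\le\omega(A)$.

\paragraph{A curve with many intersections.}

\begin{proposition}\label{prop:clifford}
There is a curve $C\in\cm$ such that $C\cdot S_0$ has at least $k+h$ points in $\Sigma_0$, counted with multiplicity.
\end{proposition}

\begin{proof}
Choose pairwise disjoint subsurfaces $H_1,\dots,H_k\subset\inte\Sigma_0$, of which the first $h$ are handles and the others are discs.

For $i\le h$, let $\alpha_i,\beta_i$ and the closed set $F_i\subset\bm$ be given by Lemma \ref{le:handle} for $H_i$, and put $v_i=u+\alpha_i\beta_i$.

For $i>h$, let $F_i$ be the closed set of cycles $C$ such that $C\cdot S_0$ has no point in $\inte H_i$, and put $v_i=u$. If we define $u$ using a map $f$ that collapses the complement of $\inte H_i$, then $\Phi_{f,0}$ is constant on $F_i$.

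So $v_i|_{F_i}=0$ for every $i$. In the expansion of $v_1\cdots v_k$, each term other than $u^k$ has the form $\alpha_iy$ with $y\in H^{2k-1}(\bm)$. Lemmas \ref{le:handle} and \ref{le:power} therefore give
$$v_1\cdots v_k=u^k\ne0 .$$
Each $v_i$ lifts to $H^2(\bm,F_i)$, so their product lifts to $H^{2k}(\bm,\bigcup F_i)$. It follows that the $F_i$ do not cover $\bm$. The complement of their union is open, and so contains a curve $C\in\cm$. The divisor $C\cdot S_0$ has at least two points in each handle and at least one in each disc, hence at least $2h+(k-h)$ points in all.
\end{proof}

\paragraph{Passing to the limit.}
We now let $n$ vary. For each $n$, Proposition \ref{prop:clifford} gives a closed embedded surface $C_n\subset X$ of genus $g(A)$ and area $\omega(A)$. It is complex in $\inte K_n$, and it has at least $k+h$ intersections with $S_0$ over $\Sigma_0$.

The sets $\inte K_n$ exhaust the K\"ahler surface $\inte\Sigma\times\C$. By Bishop's compactness theorem \cite{bishop,chirka}, a subsequence of the curves $C_n\cap\inte K_n$ converges to an effective analytic cycle $C_\infty$ in this surface. The convergence holds both as currents and for the supports on compact sets, and the area of $C_\infty$ is at most $\omega(A)$. Since this area is finite, Bishop's extension theorem shows that the closure $\overline C_\infty$ is analytic in $\inte\Sigma\times\CP^1$.

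\begin{lemma}\label{le:vertical}
Every component of $C_\infty$ has the form $\{z\}\times\C$.
\end{lemma}

\begin{proof}
Suppose not. Then some component of $\overline C_\infty$ has a proper non-constant projection to $\inte\Sigma$, and this projection is onto.

The points $z$ with $(z,\infty)\in\overline C_\infty$ form a discrete set. Choose a compact connected subsurface $\Sigma'\subset\inte\Sigma$ of genus $G$ that avoids them. Over $\Sigma'$, the cycle $C_\infty$ is non-empty and lies in $\{|w|<R\}$ for some $R$. For large $n$ in the subsequence, $C_n$ therefore misses $\Sigma'\times\{|w|=R\}$, while
$$Y=C_n\cap\big(\inte\Sigma'\times\{|w|<R\}\big)$$
is non-empty. The projection $p:Y\to\inte\Sigma'$ is proper and holomorphic. It is non-constant on each component, since a vertical component would reach $\{|w|=R\}$. So it has positive degree.

Pulling back by $p$ and extending by zero gives a map $H_c^1(\inte\Sigma';\R)\to H^1(C_n;\R)$ that multiplies the cup product pairing by $\deg p$. The pairing on the source has rank $2G$. Hence $C_n$ has genus at least $G$, which contradicts $G>g(A)$.
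\end{proof}

We can thus write $C_\infty=\sum m_j\,\{z_j\}\times\C$, and its area is $\rho\sum m_j$. It meets $S_0$ in isolated points, with multiplicities $m_j$. The intersections of $C_n$ with $S_0$ over the compact set $\Sigma_0$ accumulate at these points, so the invariance of local intersection numbers gives $\sum m_j\ge k+h$. Consequently
$$(k+h)\rho\le\rho\sum m_j\le\omega(A).\eqno\square$$

\section{Proof of the obstruction parts of Theorems \ref{thm:ball} and \ref{thm:toric}}\label{sec:apply}

A toric manifold $X_\Omega$ is rational. Its anticanonical class is represented by the toric boundary, so $c_1\cdot[\omega]>0$.

Every nef class $A$ with $A^2>0$ is positive. Indeed, the class of a symplectic sphere of square $-1$ has a nonzero Gromov invariant. It is therefore represented by an effective divisor, on which $A$ is non-negative. Also, $A$ is non-negative on all boundary divisors and positive on at least one, because they generate $H_2$. This gives $c_1(A)>0$. Since $[\omega]$ is dual to a positive combination of the boundary divisors, it also gives $\omega(A)>0$.

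\paragraph{The ball.}
Compactify $B(1)$ to $\CP^2$ with lines of area $1$. The class of degree $d$ has $k=\frac12d(d+3)$ and genus $g_d=\frac12(d-1)(d-2)$. Theorem \ref{thm:obs} gives
\begin{equation}\label{eq:ball}
c(G)\ge\frac{k+\min(k,G)}{d}\qquad\text{whenever }g_d<G .
\end{equation}
Write $G=g_m-j$. The minimality of $m$ means that $0\le j\le m-3$.

First take $d=m-1$. Then $g_d<G\le k$ and $k+G=m(m-1)-j$. Hence
$$c(G)\ge m-\frac{j}{m-1}>m-1 ,$$
and in particular $c(g_m)\ge m$.

If $j\ge1$, then $m\ge4$ and we may also take $d=m-3$. Now $k=g_m-1\ge G$ and $k+G=m(m-3)-(j-1)$. Hence
$$c(G)\ge m-\frac{j-1}{m-3},$$
and in particular $c(g_m-1)\ge m$.

\paragraph{Toric manifolds.}
Let $L$ be the ample class dual to $[\omega]$, and let $b\ge3$ be the number of lattice points on $\partial\Omega$. Then $L^2=V$ and $c_1(L)=b$. By Pick's formula,
$$g(L)=g,\qquad k(L)=V+1-g=g+b-1\ge g+1 .$$
Theorem \ref{thm:obs} with $A=L$ and $G=g+1$ gives $w_{g+1}(X_\Omega)\le V/(V+2)$.

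To bound $w_g$, choose an edge of $\Omega$, of lattice length $l$, and let $\Gamma$ be the sphere over it. Choose integral affine coordinates in which this edge is $[0,l]\times\{0\}$ and $\Omega$ lies in the positive quadrant, with one adjacent edge on the vertical axis. The other adjacent edge passes through $(l',1)$, where $l'=l-\Gamma^2$. If $l'\le1$, then the part of $\Omega$ at height at least $1$ lies in the strip $0\le x\le1$, and $\Omega$ has no interior lattice point. So $l'\ge2$.

Put $A=L-\Gamma$. This class has intersection number $l'$ with $\Gamma$. Its intersection number with any other boundary divisor is at most one less than that of $L$. So $A$ is nef. Its polygon is the part of $\Omega$ at height at least $1$. This has non-empty interior because $g\ge1$, so $A^2>0$. Using $c_1(\Gamma)=\Gamma^2+2$, we compute
$$g(A)=g-(l'-1)<g,\qquad k(A)=k(L)-l-1,\qquad\omega(A)=V-l .$$
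Thus $k(A)-g=b-l-2\ge0$, since $\partial\Omega$ has a lattice point off the chosen edge, and $k(A)+g=V-l=\omega(A)$. Theorem \ref{thm:obs} with $G=g$ now gives $w_g(X_\Omega)\le1$. \hfill$\square$

\section{Embedding thickened surfaces: proof of Theorem \ref{thm:constr}}\label{sec:constr}

Let $\Delta=X_\Omega\setminus X_\Omega^\circ$ be the toric boundary. The class $L$ is very ample. By Bertini's theorem, it contains a smooth connected curve $Q$ that avoids the toric fixed points and is transverse to $\Delta$. This curve has genus $g$. Write $\sigma=\omega|_Q$, and choose a subsurface $\Sigma_g\subset Q\setminus\Delta$ whose complement is a disc.

\paragraph{Step 1 (a flat model over $\Sigma_g$):}
The normal bundle of $Q$ has positive degree. It therefore has a unitary connection form $a$, with integral $1$ on the fibre circles, such that $da=-\kappa\sigma$ for a function $\kappa\ge0$ supported in a small disc disjoint from $\Sigma_g$ and $\Delta$. The restriction $H^1(Q;\R)\to H^1(\Sigma_g;\R)$ is onto. After adding a closed form to $a$, we may thus assume that the connection has trivial holonomy over $\Sigma_g$.

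Let $r$ be $\pi$ times the squared norm on the fibres. For small $\delta>0$, the symplectic neighbourhood theorem identifies a neighbourhood of $Q$ with the disc bundle $\{r<\delta\}$, with
$$\omega=\sigma+d(ra)=(1-r\kappa)\,\sigma+dr\wedge a .$$
We take $\delta$ so small that $\delta\kappa<1$, that the neighbourhood stays away from the fixed points, and that $\Delta$ meets it only over small discs about the points of $Q\cap\Delta$. We choose these discs disjoint from $\Sigma_g$ and from the support of $\kappa$.

Over each of these discs, a flat trivialization defines a projection to the fibre. The intersections of $\Delta$ with $Q$ are transverse and positive. After decreasing $\delta$, we may therefore assume that this projection restricts to an orientation-preserving local diffeomorphism on $\Delta$.

\paragraph{Step 2 (inflation):}
Choose a smooth non-decreasing function $\chi:[0,\delta]\to[-1,0]$ that is affine near $0$, with $\chi(0)=-1$, and that vanishes near $\delta$. The form
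$$\tau=d(\chi(r)a)=\chi'(r)\,dr\wedge a-\chi(r)\kappa\,\sigma$$
extends smoothly over $Q$, and by zero to the rest of $X_\Omega$. It is a Thom form for $Q$, so $[\tau]=[\omega]$. For $t\ge0$, we have on the disc bundle
$$\omega+t\tau=(1-r\kappa-t\chi\kappa)\,\sigma+(1+t\chi')\,dr\wedge a .$$
Both coefficients are positive. So $\omega_t=(\omega+t\tau)/(1+t)$ is a path of cohomologous symplectic forms.

By Step 1, $\tau$ is non-negative on the components of $\Delta$, which are therefore $\omega_t$-symplectic. Over $\Sigma_g$, the function $\kappa$ vanishes and the connection is trivial. With respect to $\omega_t$, this part of the bundle is the symplectic product of $(\Sigma_g,\sigma/(1+t))$ and a disc of area
$$\rho_t=\frac{\delta+t}{1+t}.$$
It is disjoint from $\Delta$.

\paragraph{Step 3 (returning to $\omega$):}
Choose a smooth family of one-forms $\lambda_t$ with $d\lambda_t=\partial_t\omega_t$. Near each fixed point, use toric Darboux coordinates, in which $\Delta$ is the union of the two coordinate axes. There $\omega_t=\omega/(1+t)$. After adding exact forms, we may assume that near these points $\lambda_t$ is a constant multiple of the radial Liouville form. The Moser vector field of $\lambda_t$ is then radial near the fixed points, and so tangent to $\Delta$.

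Along the rest of $\Delta$, add to $\lambda_t$ the differential of a function that vanishes on $\Delta$ and near the fixed points. Choose its normal derivative so that the resulting form annihilates the $\omega_t$-orthogonal complement of $T\Delta$. The Moser vector field is now tangent to $\Delta$ everywhere, and its flow identifies $(X_\Omega^\circ,\omega)$ with $(X_\Omega^\circ,\omega_t)$.

Hence $w_g(X_\Omega^\circ)\ge\rho_t$ for all $t$. Letting $t\to\infty$ proves Theorem \ref{thm:constr}. \hfill$\square$

\medskip
Together with section \ref{sec:apply}, this proves Theorem \ref{thm:toric}. For the triangle with vertices $(0,0)$, $(m,0)$, $(0,m)$, we have $X_\Omega^\circ\subset B(m)$ and $g=g_m$. So $c(G)\le c(g_m)\le m$ for $G\le g_m$, which completes the proof of Theorem \ref{thm:ball}.

\end{document}
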